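\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
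\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Smoothness of stochastic mean curvature flow]{Smoothness at almost
every time for a stochastic mean curvature flow of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study mean curvature flow in $\R^3$ beyond its singularities, under a
Brownian normal forcing that is constant in space. Let the noise intensity
satisfy $0<\sigma\le\sqrt2$, and let the initial set be an arbitrary compact
or closed periodic set. We prove that almost surely, outside a closed set of
times of measure zero, the outer level set flow is bounded by a smooth
embedded surface and solves the equation classically. No monotonicity formula
is used. We show instead that the loss of area controls a Gaussian
isoperimetric deficit, and that flat parts of the front become smooth with
overwhelming probability. These two estimates are critical in $\R^3$, where
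they still allow isolated singular points at all times. We show that the
oscillations of the noise remove such points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Motion by mean curvature is the gradient flow of the area functional and the
basic model for an interface driven by surface tension. A closed hypersurface
moving by this law becomes singular in finite time. The evolution can be
continued as a Brakke flow \cite{Brakke} or as a level set flow
\cite{ES1,CGG}, and a central problem is to decide how smooth these weak
solutions are. For mean convex hypersurfaces the size of the singular set was
determined by White \cite{White}. For general closed surfaces in $\R^3$, the
proof of the multiplicity one conjecture by Bamler and Kleiner \cite{BK} shows
that the outermost flows are smooth at almost every time. Both results rest on
Huisken's monotonicity formula and on the self-similar blow-up limits that it
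produces.

Random perturbations of the flow go back to Kawasaki and Ohta \cite{KO}. We
consider the most studied one. The boundary of a set $K_t\subset\R^d$ moves
with outer normal velocity
\begin{equation}\label{eq:smcf}
  V\,dt=-H\,dt+\sigma\circ dW,
\end{equation}
where $H$ is the sum of the principal curvatures, positive for balls, and $W$
is a real-valued Wiener process. The equation is invariant under parabolic
rescaling. The noise is therefore as strong at small scales as at large ones,
and a blow-up does not remove it.

The theory of Lions and Souganidis \cite{LS1,LS2} provides a global level set
solution of \eqref{eq:smcf}, with no regularity beyond continuity. Dirr,
Luckhaus and Novaga \cite{DLN} constructed classical solutions up to a random
time, and Xu and Zhou \cite{XZ} recently did so for space-dependent noise. The
effect of the noise on particular fattening curves is studied in
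\cite{DLN,SY}. Global solutions with more regularity have been constructed for
graphs \cite{EvR,HRvR,DHR}; see \cite{GGLS} for their large-time behavior and
\cite{WZ} for thermal noise. Closest to the present paper is the work of
Dabrock, Hofmanov\'a and R\"oger \cite{DHR}. For $\sigma=1$ they obtain
Lipschitz graphs with square integrable Hessian in every dimension. They also
observe that the expected loss of area controls the whole second fundamental
form, and that the It\^o correction destroys Huisken's formula. None of these
works says whether a closed surface is ever smooth again after its first
singular time.

We answer this question in the physical dimension $d=3$, for all
$0<\sigma\le\sqrt2$ and without any assumption on the regularity of the
initial set. \emph{Almost surely, the flow is a smooth classical solution on
an open set of times of full measure.} This is a stochastic counterpart of the
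consequence of \cite{BK} quoted above. There are more singularities to deal
with than in the deterministic case, because the noise drives distinct sheets
into each other. On the other hand, the proof uses the noise at every step,
and it needs no classification of singularities.

Several of our tools have a history. Absorbing a rough forcing into a parallel
set is a familiar device for \eqref{eq:smcf}, compare \cite{LS2,DLN}. Our
approximation is a thresholding scheme \cite{Evans,BG} with a random
threshold. For $\sigma^2=2$ it is the evolving set process of Morris and Peres
\cite{MP}, whose continuous counterpart was studied by Coulibaly-Pasquier and
Miclo \cite{CM}. The link with Gaussian isoperimetry is in the spirit of the
semigroup and martingale proofs of that inequality \cite{BL,BM}. The
improvement of flatness is modeled on Savin's theory \cite{Savin}. We use
Cameron--Martin shifts much as monotone families of solutions are used in
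generic regularity theory, see for instance \cite{FRS}. The last step relies on
the Sard theorem of Ferry and Fu \cite{Ferry,Fu} for distance functions and on
smoothing by double offsets \cite{CCLT}.

We fix notation in Section~\ref{sec:notation} and state the result in
Section~\ref{sec:results}. Section~\ref{sec:comparison} collects consequences
of the comparison principle. The approximation is introduced in
Section~\ref{sec:scheme}, and in Section~\ref{sec:apriori} it is used to bound
the set where the front is not flat. Section~\ref{sec:flat} shows that flat
fronts become smooth, and Section~\ref{sec:removal} completes the proof. The
facts about distance functions needed there are in Appendix~\ref{sec:dist}.

\section{Notation}\label{sec:notation}

\subsection*{Sets and functions}
Let $d\ge2$ and $n=d-1$. Evolving sets and level set functions are
$\Z^d$-periodic and are also viewed on the torus $\T^d$. Balls, half-spaces
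and weights live on $\R^d$. We write $\complement A=\R^d\setminus A$, and for
$r\ge0$
\begin{gather*}
  A^r=A+\bar B_r,\qquad A^{-r}=\{x:\bar B_r(x)\subset A\},\\
  v^r(x)=\max_{\bar B_r(x)}v,\qquad v^{-r}(x)=\min_{\bar B_r(x)}v.
\end{gather*}
A \emph{dyadic number} is an integer power of $2$, and a \emph{dyadic time} is
a positive integer multiple of a dyadic number.

\subsection*{Stochastic processes}
Let $W$ be the canonical Wiener process and $(\F_t)$ its augmented filtration.
We put $\zeta=\sigma W$ and $\kappa=\sigma^2/2\in(0,1]$, and we write
$Y[\zeta]$ to display the dependence of a quantity on the path. The rescaling
$(x,t,\zeta)\mapsto(x/r,t/r^2,\zeta/r)$ preserves the equation and the law of
$\zeta$, and changes only the period. Constants $C,c>0$ depend only on $d$ and
$\sigma$ unless we indicate otherwise. In particular they do not depend on the
period.

\subsection*{Gaussian inequalities}
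Let $\Phi$ be the standard normal distribution function. The profile
$\I=\Phi'\circ\Phi^{-1}$ is concave and $\frac12$-H\"older on $[0,1]$. Let $h$
vanish on $[0,s]$ with $\dot h\in L^2$. By the Cameron--Martin theorem and the
Neyman--Pearson lemma, every Borel set $A$ of paths satisfies
\begin{equation}\label{eq:NP}
  \P(\zeta+h\in A\mid\F_s)\le
  \Phi\bigl(\Phi^{-1}(\P(\zeta\in A\mid\F_s))+\|\dot h\|_{L^2}/\sigma\bigr).
\end{equation}
Hence, for every functional $0\le Y\le1$,
\begin{equation}\label{eq:TV}
  \bigl|\E\bigl(Y[\zeta+h]-Y[\zeta]\mid\F_s\bigr)\bigr|
  \le\|\dot h\|_{L^2}/\sigma .
\end{equation}
For the standard Gaussian measure $\gamma$ on $\R^d$ we have the
finite-dimensional form of \eqref{eq:NP} and the isoperimetric inequality
\cite{Borell},
\begin{equation}\label{eq:iso}
  \Phi^{-1}(\gamma(A+y))\le\Phi^{-1}(\gamma(A))+|y|,\qquad
  \Phi^{-1}(\gamma(A^r))\ge\Phi^{-1}(\gamma(A))+r .
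\end{equation}
Let $P_\gamma(A)$ be the integral of the density of $\gamma$ against the
perimeter measure $|D\one_A|$. The stability theorem of Barchiesi, Brancolini
and Julin \cite{BBJ} gives, with an absolute constant,
\begin{equation}\label{eq:BBJ}
  \inf_{\Pi\text{ half-space}}\gamma(A\triangle\Pi)^2
  \le C\bigl(P_\gamma(A)-\I(\gamma(A))\bigr).
\end{equation}

\subsection*{The level set equation}
With $F(p,X)=\tr X-p\cdot Xp/|p|^2$, the level set form of \eqref{eq:smcf} is
\begin{equation}\label{eq:level}
  \partial_tu=F(\nabla u,D^2u)+\dot\zeta\,|\nabla u| .
\end{equation}
For $C^1$ paths we use the standard viscosity theory \cite{CGG,ES1,Giga}:
existence and comparison for bounded uniformly continuous data, stability under
half-relaxed limits, and invariance under nondecreasing continuous relabeling.
We write $S_t$ for the solution semigroup when $\zeta=0$. For continuous
periodic $v$, the set $\{S_tv>c\}$ depends only on the set $\{v>c\}$. For
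continuous paths, $u$ is the uniform limit of the solutions with smooth paths,
see Lemma~\ref{lem:dilation}. This is the pathwise solution of
\cite{LS1,LS2}.

\section{Results}\label{sec:results}

\begin{definition}\label{def:flow}
Let $K_0\subset\R^d$ be a nonempty closed periodic set, and let $u$ solve
\eqref{eq:level} with $u(\cdot,0)=u_0=-\dist(\cdot,K_0)$.
\begin{enumerate}[(i)]
\item The \emph{outer flow} of $K_0$ is $K=\{u\ge0\}$, with time slices $K_t$.
Its \emph{front} $\Gamma$ is the boundary of $K$ in $\R^d\times(0,\infty)$.
\item Let $\sd(x,t)=\dist(x,K_t)-\dist(x,\complement K_t)$ and
$\varrho=\sd+\zeta$. A point of $\Gamma$ is \emph{regular} if it has a
space-time neighborhood in which $\nabla^k\varrho$ and
$\partial_t\nabla^k\varrho$ exist and are continuous for all $k\ge0$, and in
which
\begin{equation}\label{eq:classical}
  \partial_t\varrho=\Delta\varrho\quad\text{on }\Gamma .
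\end{equation}
\item The other points of $\Gamma$ form the closed set $\Sing$. A time $t>0$ is
\emph{singular} if $(x,t)\in\Sing$ for some $x$.
\end{enumerate}
\end{definition}

\begin{remark}
Near a regular point $\partial K_t$ is a $C^\infty$ embedded hypersurface. On
it $\Delta\varrho=H$ and $V\,dt=-d\sd$, so \eqref{eq:classical} is the equation
\eqref{eq:smcf} in the classical sense of \cite{DLN}.
\end{remark}

\begin{theorem}[Smoothness at almost every time]\label{thm:main}
Let $d\in\{2,3\}$ and $0<\sigma\le\sqrt2$, and let $K_0$ be any nonempty closed
periodic set. Then almost surely the singular times form a relatively closed
subset of $(0,\infty)$ of Lebesgue measure zero. On the complementary open set
of times, $\partial K_t$ is a smooth embedded closed hypersurface of $\T^d$,
possibly empty, and moves classically by \eqref{eq:smcf}.
\end{theorem}

\begin{remark}[Compact initial sets]
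The theorem also holds for the outer flow of a compact set $K_0\subset B_R$ in
$\R^d$. Indeed, truncating $u_0$ at $-1$ does not change $K$, and comparison
with planes then gives $u=-1$ outside $B_{R+1+\zeta(t)}$. Repeat $K_0$ with a
large period $L$. Until $R+1+\zeta(t)$ reaches $L/4$, the periodic solution is
the maximum of the translates of $u$. Now rescale, apply the theorem, and let
$L\to\infty$.
\end{remark}

\begin{remark}
Singular times do occur. A ball can shrink to a point, and the two boundary
spheres of a shell collide with positive probability. We make no claim of
smoothness for $d\ge4$ or for $\sigma>\sqrt2$. The bound on $\sigma$ enters
only in Sections~\ref{sec:scheme} and~\ref{sec:apriori}.
\end{remark}

\begin{remark}[Outline of the proof]
Proposition~\ref{prop:apriori} shows that at almost every time the front fails
to be flat at scale $r$ only on a set of expected volume $O(r^3)$.
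Proposition~\ref{prop:flat} shows that flat parts are very unlikely to become
singular. Both hold in every dimension, and together they cover the singular
points at almost every time by $O(r^{3-d})$ balls of radius $r$, in
expectation. This proves the theorem for curves. For surfaces it still allows
finitely many singular points to persist, for example infinitely thin necks
between two sheets.

To exclude them we use that a bounded number of defects can be repaired by one
event whose probability does not depend on $r$. On this event the noise quickly
pushes the front outwards to a noncritical distance and then pulls it back
slightly. The zero--one law of L\'evy turns this positive probability into
probability one.
\end{remark}

\section{Comparison estimates}\label{sec:comparison}

The first lemma says that a change of the path can be traded for a parallel
set.

\begin{lemma}\label{lem:dilation}
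The solution map of \eqref{eq:level} extends to continuous paths, with
$|u[\zeta]-u[\tilde\zeta]|(\cdot,t)\le\max_{[0,t]}|\zeta-\tilde\zeta|$ for
paths starting at $0$. The solution is $1$-Lipschitz in $x$ and has the
following properties.
\begin{enumerate}[(i)]
\item Let $r\ge0$ be continuous on a time interval on which $\xi=\pm\zeta+r$ is
$C^1$. Then $(\pm u)^{r(t)}$ is a viscosity subsolution of \eqref{eq:level}
with path $\xi$ on that interval.
\item If $h\ge0$ is continuous and $h(0)=0$, then
$K_t[\zeta]^{h(t)}\subset K_t[\zeta+h]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lipschitz bound follows from translation invariance. Let first $\zeta$ and
$r>0$ be $C^1$, and let $u^{r(t)}-\varphi$ have a local maximum at $(x_0,t_0)$.
Choose $|e_0|\le1$ such that the maximum defining $u^{r(t_0)}(x_0,t_0)$ is
attained at $y_0=x_0+r(t_0)e_0$. Then $u(y,t)-\varphi(y-r(t)e,t)$ has a local
maximum at $(y_0,t_0,e_0)$, subject to $|e|\le1$. Maximality in $e$ gives
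$\nabla\varphi\cdot e_0=|\nabla\varphi|$. Testing $u$ with
$\varphi(y-r(t)e_0,t)$ therefore gives the subsolution inequality for the path
$\zeta+r$. The same applies to $-u$, which solves \eqref{eq:level} with path
$-\zeta$.

Now take $r=\delta+\tilde\zeta-\zeta$ with $\delta>\max|\zeta-\tilde\zeta|$.
Since $u_0^\delta\le u_0+\delta$, comparison gives
$u[\zeta]\le u[\zeta]^{r(t)}\le u[\tilde\zeta]+\delta$. This yields the
extension. Taking $r=\delta+h$ and letting $\delta\to0$ gives
$u[\zeta]^{h(t)}\le u[\zeta+h]$. This inequality and (i) pass to uniform limits
of paths.
\end{proof}

\begin{lemma}[Balls]\label{lem:balls}
Let $s<t$, $\rho>0$ and $\rho_\pm=\rho-\max_{[s,t]}\pm(\zeta-\zeta(s))$.
\begin{enumerate}[(i)]
\item If $B_\rho(x)\subset\complement K_s$ and $\rho_+^2>2n(t-s)$ with
$\rho_+>0$, then $\complement K_t$ contains the open ball about $x$ of radius
$\rho-(\zeta(t)-\zeta(s))-2n(t-s)/\rho_+$.
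\item If $B_\rho(x)\subset K_s$ and $\rho_-^2>2n(t-s)$ with $\rho_->0$, then
$K_t$ contains the open ball about $x$ of radius
$\rho+(\zeta(t)-\zeta(s))-2n(t-s)/\rho_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) let $r=\rho-\rho_+-(\zeta-\zeta(s))\ge0$. Then $u^{r}$ is a subsolution
of the unforced equation, and it is negative on $B_{\rho_+}(x)$ at time $s$. By
comparison with shrinking spheres, at time $t$ it is negative on the ball of
radius $(\rho_+^2-2n(t-s))^{1/2}\ge\rho_+-2n(t-s)/\rho_+$. Adding $r(t)$ to
this radius gives (i). For (ii) argue in the same way with the set where
$-u\le0$.
\end{proof}

\begin{definition}
We call $K_t$ \emph{$\eps$-flat at $(x,r)$} if there are a unit vector $e$ and
$b\in\R$ such that
\[
  \{y\cdot e<b-\eps r\}\subset K_t\subset\{y\cdot e\le b+\eps r\}
  \quad\text{within }B_{r/\eps}(x).
\]
This always holds for $\eps=1$. Let $\eps_r(x,t)\in[0,1]$ be the infimum of
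such $\eps$.
\end{definition}

The plane may miss the ball, so $\eps_r$ is small far from the front. Directly
from the definition,
\begin{equation}\label{eq:elementary}
  \eps_r(y,t)\le2\eps_r(x,t)\ \text{ if }|x-y|\le r,\qquad
  \eps_{\theta r}(x,t)\le\eps_r(x,t)/\theta\ \text{ if }\theta\le1 .
\end{equation}

\begin{lemma}[Persistence of flatness]\label{lem:persist}
Let $s\le t\le s+3r^2$ and $\omega=r^{-1}\max_{[s,t]}|\zeta-\zeta(s)|$. Suppose
that $K_s$ is $\eps$-flat at $(x,r)$ with data $(e,b)$ and that
$\eps(1+\omega)\le c$. Then $K_t$ is $C\eps$-flat at $(x,r)$ with data
$(e,b+\zeta(t)-\zeta(s))$. In all cases
\begin{equation}\label{eq:persist}
  \eps_r(x,t)\le C(1+\omega)\,\eps_r(x,s).
\end{equation}
\end{lemma}

\begin{proof}
Let $r=1$ and $\rho=1/(4\eps)$, so that $\omega\le\rho/4$. Take
$y\in B_\rho(x)$ with
$\vartheta:=y\cdot e-b-\eps>\zeta(t)-\zeta(s)+8n/\rho$, and put
$z=y+(\rho-\vartheta)_+e$. The ball $B_\rho(z)$ lies in $B_{1/\eps}(x)$ and
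misses $K_s$. By Lemma~\ref{lem:balls},
$\dist(z,K_t)\ge\rho-(\zeta(t)-\zeta(s))-8n/\rho>|y-z|$. Hence $y\notin K_t$.
The other inclusion is symmetric. If $\eps(1+\omega)>c$, then
\eqref{eq:persist} is trivial.
\end{proof}

Our first use of randomness is to show that very thin parts of either phase are
unlikely. We call $K_t$ \emph{$(\rho,\delta)$-thick} in a set $U$ if, for both
$A=K_t$ and $A=\complement K_t$, every point of $A\cap U$ lies within distance
$\rho$ of a point of $A^{-\delta}$.

\begin{lemma}[Thickness]\label{lem:thick}
For $s<t$ and $\rho\le R$,
\[
  \P\bigl(K_t\text{ is not $(\rho,\delta)$-thick in }B_R(x)\mid\F_s\bigr)
  \le C(R/\rho)^d\,\delta/\sqrt{t-s}.
\]
\end{lemma}

\begin{proof}
Let $h$ increase linearly from $0$ to $\delta$ on $[s,t]$ and be constant
otherwise. Let $B$ be a ball of radius $\rho/2$. If $K_t[\zeta]$ meets $B$,
then $K_t[\zeta+h]^{-\delta}$ meets $B$ by Lemma~\ref{lem:dilation}(ii). By
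\eqref{eq:TV}, the conditional probability that $K_t$ meets $B$ while
$K_t^{-\delta}$ does not is at most $\delta/(\sigma\sqrt{t-s})$. The shift $-h$
gives the same bound for $\complement K_t$. Now cover $B_R(x)$ by
$C(R/\rho)^d$ such balls.
\end{proof}

\section{Approximation by random thresholding}\label{sec:scheme}

We split the curvature term into a fraction $\kappa$, which is combined with
the noise, and the remaining fraction $1-\kappa$. Fix a dyadic number
$\bar\tau$ and an integer $m\ge2$, and put
\[
  \tau=\bar\tau/m,\qquad t_k=k\tau,\qquad \varsigma=\sigma\sqrt\tau,\qquad
  a_k=\zeta(t_{k+1})-\zeta(t_k).
\]
Let $s_k=(1-\kappa)\bar\tau$ if $m$ divides $k+1$, and $s_k=0$ otherwise. Let
$P=e^{\kappa\tau\Delta}$, so that $Pv(x)$ is the mean of $v(x+\varsigma Z)$ for
a standard Gaussian vector $Z$. For Lipschitz $v$, let $M_av(x)$ be the
quantile of order $\Phi(a/\varsigma)$ of $v(x+\varsigma Z)$. It is unique
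because the law of this variable has connected support, and
\begin{equation}\label{eq:quantile}
  \{M_av>c\}=\{P\one_{\{v>c\}}>\Phi(-a/\varsigma)\},\qquad M_a(-v)=-M_{-a}v .
\end{equation}
Starting from $u_0$, we define
\[
  u_{k+1}=S_{s_k}M_{a_k}u_k .
\]
Both $S_s$ and $M_a$ are monotone and commute with translations and with the
addition of constants. In particular $(S_sv)^r\le S_s(v^r)$ and
$(M_av)^r\le M_a(v^r)$ for $r\ge0$. By \eqref{eq:iso} and \eqref{eq:quantile}
we also have $(M_av)^r\le M_{a+r}v$ and $M_av\le M_{a-r}(v^r)$. Combining
these, separately for $r'\le r$ and for $r'>r$, gives a discrete form of
Lemma~\ref{lem:dilation}:
\begin{equation}\label{eq:discdil}
  (S_sM_av)^{r'}\le S_sM_{a+r'-r}(v^r)\qquad\text{for }r,r'\ge0 .
\end{equation}
For a level $c<0$ let $E_k=\{u_k>c\}$.

\begin{lemma}\label{lem:conv}
There is a sequence of parameters $(\bar\tau,m,c)$ with $\bar\tau\to0$ along
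which, almost surely, $\one_{E_{t/\tau}}\to\one_{K_t}$ pointwise for every
dyadic time $t$.
\end{lemma}

\begin{proof}
Fix an integer $T$, and let $\omega$ be the largest oscillation of $\zeta$ on a
subinterval of $[0,T]$ of length $\bar\tau$. Put
$\mathcal S=S_{(1-\kappa)\bar\tau}M_0^m$ and
$\Delta_i=\zeta((i+1)\bar\tau)-\zeta(i\bar\tau)$. Apply \eqref{eq:discdil} for
$im\le k<(i+1)m$ with the radii $r_k=\omega-(\zeta(t_k)-\zeta(t_{im}))$. This
gives $u_{(i+1)m}^{\omega-\Delta_i}\le\mathcal S(u_{im}^\omega)$. For either
sign of $\Delta_i$ it follows that
\[
  u_{(i+1)m}^{\omega}\le\bigl(\mathcal S(u_{im}^\omega)\bigr)^{\Delta_i}.
\]
Define $U_0=u_0$ and $U_{i+1}=(\mathcal SU_i)^{\Delta_i}$. By induction
$u_{im}^\omega\le U_i+\omega$, and by symmetry $|u_{im}-U_i|\le\omega$. By
Lemma~\ref{lem:dilation}(i), the same argument applies to
$u(\cdot,i\bar\tau)$, with $S_{\bar\tau}$ in place of $\mathcal S$.

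The convergence theorem for thresholding \cite{Evans,BG} states that
$M_0^mv\to S_{\kappa\bar\tau}v$ uniformly as $m\to\infty$, for every continuous
periodic $v$. All the operators involved are nonexpansive in the supremum norm.
Hence
\[
  \limsup_{m\to\infty}\max_{i\bar\tau\le T}
  \|u_{im}-u(\cdot,i\bar\tau)\|_\infty\le2\omega .
\]
For $T=j$ and $c=-1/j$, choose $\bar\tau$ and then $m$ so that this maximum is
less than $1/j$ with probability at least $1-2^{-j}$. On that event
$K_t\subset E_{t/\tau}\subset\{u(\cdot,t)>-2/j\}$ for the multiples $t\le j$ of
$\bar\tau$. The Borel--Cantelli lemma completes the proof.
\end{proof}

Put
\[
  v_k=P\one_{E_k},\qquad w_k=S_{s_k}v_k,\qquad \mu_k=|D\one_{E_k}| .
\]
By \eqref{eq:quantile} and the geometric invariance of $S_s$, we have
$E_{k+1}=\{w_k>\Phi(-a_k/\varsigma)\}$. The threshold is uniformly distributed
on $(0,1)$ and independent of $\F_{t_k}$. With the coarea formula we obtain the
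exact identities
\begin{equation}\label{eq:means}
  \E(\one_{E_{k+1}}\mid\F_{t_k})=w_k,\qquad
  \E(\mu_{k+1}\mid\F_{t_k})=|\nabla w_k|\,dx .
\end{equation}

\begin{lemma}[Area bound]\label{lem:area}
Let $k<j$ and $p(x)=\P(x\in E_j\mid\F_{t_k})$. Then, as measures,
\[
  \E(\mu_j\mid\F_{t_k})\le\frac{\I(p)}{\sigma\sqrt{t_j-t_k}}\,dx .
\]
\end{lemma}

\begin{proof}
Let $h$ increase linearly from $0$ to $a$ on $[t_k,t_j]$ and be constant
otherwise. By \eqref{eq:discdil}, $E_j[\zeta]^a\subset E_j[\zeta+h]$. So
\eqref{eq:NP} gives
\[
  \P(x\in E_j^a\setminus E_j\mid\F_{t_k})\le
  \Phi\Bigl(\Phi^{-1}(p(x))+\frac{a}{\sigma\sqrt{t_j-t_k}}\Bigr)-p(x).
\]
In particular, the functions $(1-\dist(\cdot,E_j)/a)_+$ decrease to
$\one_{E_j}$ almost everywhere as $a\to0$. Their gradients are bounded by
$a^{-1}\one_{E_j^a\setminus E_j}$. Divide by $a$, let $a\to0$, and use the
lower semicontinuity of the total variation and Fatou's lemma.
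\end{proof}

\section{A priori estimates}\label{sec:apriori}

The aim of this section is the following bound. It is essential for $d=3$ that
no logarithm is lost.

\begin{proposition}[Flatness off a small set]\label{prop:apriori}
There is $N=N(d)$ with the following property. For almost every $t_0>0$ there
is $C_0<\infty$ such that
\[
  \E\int_{\T^d}\eps_r(x,t)^N\,dx\le C_0r^3
\]
for all sufficiently small dyadic $r$ and all dyadic times
$t\in[t_0-2r^2,t_0]$.
\end{proposition}

The proof is given at the end of the section. We first localize the energy
inequality for the deterministic step, using the regularization of Evans and
Spruck \cite{ES1,ES4}. Let $\psi(y)=\exp(-\sqrt{1+|y|^2})$, and note that
$|\nabla\psi|\le\psi$.

\begin{lemma}\label{lem:step}
Let $v$ be smooth and periodic with periodicity cell $\T$, let $0\le s\le1$,
and let $w=S_sv$. There are numbers $D(x)\ge0$, depending measurably on
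$(v,x)$, with
\begin{equation}\label{eq:Dtotal}
  \int_\T D(x)\,dx\le C\int_\T(|\nabla v|-|\nabla w|)
\end{equation}
and the following property. Let $\phi\in C^1(\R^d)$ satisfy $0\le\phi\le\psi$
and $|\nabla\phi|\le\psi$, and let $0<\lambda\le1$. Then both
$|\int\phi\,(w-v)|$ and $\int\phi\,(|\nabla v|-|\nabla w|)$ are at most
\[
  C\lambda^{-1}D(0)+C\lambda s\int\psi\,|\nabla v| .
\]
\end{lemma}

\begin{proof}
Let $v^{(j)}$ be the smooth solution of $\partial_tv^{(j)}=Q_jH_j$ with initial
datum $v$, where $Q_j=(j^{-2}+|\nabla v^{(j)}|^2)^{1/2}$ and
$H_j=\nabla\cdot(\nabla v^{(j)}/Q_j)$. Then $v^{(j)}(s)\to w$ uniformly, and
\begin{equation}\label{eq:brakke}
  \frac{d}{dt}\int\phi\,Q_j
  =-\int\phi\,H_j^2Q_j-\int H_j\,\nabla\phi\cdot\nabla v^{(j)} .
\end{equation}
With $\psi_x=\psi(\cdot-x)$ define
\[
  D(x)=\liminf_{j\to\infty}\Bigl[\int_0^s\!\!\int\psi_xH_j^2Q_j
  +\int\psi_x\bigl(Q_j(s)-|\nabla w|\bigr)\Bigr].
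\]
The second term has nonnegative lower limit, by lower semicontinuity. Fatou's
lemma and the energy identity on $\T$ give \eqref{eq:Dtotal}.

Pass to a subsequence that realizes $D(0)$. Each of the two terms then has
upper limit at most $D(0)$. Lower semicontinuity with the weight $\psi-\phi$
also gives $\limsup\int\phi\,(Q_j(s)-|\nabla w|)\le D(0)$. By \eqref{eq:brakke}
with the weight $\psi$, we have $\int\psi\,Q_j(t)\le C\int\psi\,Q_j(0)$ for
$t\le1$. Hence
\[
  \limsup_j\int_0^s\!\!\int\psi\,|H_j|Q_j
  \le\lambda^{-1}D(0)+C\lambda s\int\psi\,|\nabla v| .
\]
The first bound now follows from $\partial_tv^{(j)}=Q_jH_j$, and the second
from \eqref{eq:brakke}.
\end{proof}

Next we bound the distance from half-spaces in $L^1$,
\[
  \beta(x,t,R)=R^{-d}\inf_{\Pi\text{ half-space}}
  \bigl|(K_t\triangle\Pi)\cap B_R(x)\bigr| .
\]
The idea is the following. If little area is lost, then the indicator function
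and the perimeter measure both evolve in the mean by the heat equation.
Lemma~\ref{lem:area} then becomes a reverse Gaussian isoperimetric inequality.

\begin{lemma}\label{lem:L1}
Let $N_0=2d+10$. There is a deterministic nonincreasing function $f$ with
$0\le f(t)\le Ct^{-1/2}$ such that, for all dyadic times $t$ and all dyadic
numbers $R$,
\[
  \E\int_{\T^d}\beta(x,t,R)^{N_0}\,dx\le CR\,\bigl(f(t)-f(t+R^2)\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Local loss of area.} Consider a scheme for which $t=t_k$ and
$t+R^2=t_l$ are multiples of $\bar\tau$, and rescale so that $R=1$. Let
$D_j(x)$ be the quantity of Lemma~\ref{lem:step} for $(v_j,s_j)$. Since
$|\nabla v_j|\le P\mu_j$, the quantity
\[
  \D(x)=\sum_{j=k}^{l-1}\E\Bigl(D_j(x)
  +\int\psi_x\,(P\mu_j-|\nabla v_j|)\Bigm|\F_t\Bigr)
\]
is a sum of nonnegative terms. By \eqref{eq:Dtotal} and \eqref{eq:means}, the
total perimeter $\mu_j(\T)$ is a supermartingale, and
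\begin{equation}\label{eq:sumD}
  \E\int_\T\D(x)\,dx\le C\,\E\bigl(\mu_k(\T)-\mu_l(\T)\bigr).
\end{equation}
Moreover, $s_j\ne0$ only if $t_j-t\ge(i-\frac12)\bar\tau$ is the last small
step of the $i$-th interval of length $\bar\tau$. So Lemma~\ref{lem:area} gives
\begin{equation}\label{eq:mass}
  \sum_{j=k}^{l-1}s_j\,\E\Bigl(\int\psi\,|\nabla v_j|\Bigm|\F_t\Bigr)
  \le C\bar\tau\sum_{1\le i\le1/\bar\tau}(i\bar\tau)^{-1/2}\le C .
\end{equation}

\emph{Step 2: Reverse isoperimetric inequality.} Take $x=0$ and suppose that
$\D=\D(0)\le1$. Let $0<\ell\le1$, and let $\phi_j$ be the heat kernel at time
$\ell^2+\kappa(t_l-t_j)$. Then $P\phi_{j+1}=\phi_j$ and
$\phi_j+|\nabla\phi_j|\le C\ell^{-d-1}\psi$. By \eqref{eq:means},
\begin{align*}
  \E\Bigl(\int_{E_{j+1}}\phi_{j+1}\Bigm|\F_{t_j}\Bigr)
  &=\int_{E_j}\phi_j+\int\phi_{j+1}(w_j-v_j),\\
  \E\Bigl(\int\phi_{j+1}\,d\mu_{j+1}\Bigm|\F_{t_j}\Bigr)
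  &=\int\phi_j\,d\mu_j-\int\phi_{j+1}(P\mu_j-|\nabla v_j|)\\
  &\quad-\int\phi_{j+1}(|\nabla v_j|-|\nabla w_j|).
\end{align*}
Sum over $j$, and use \eqref{eq:mass} and Lemma~\ref{lem:step} with
$\lambda=\sqrt\D$. (If $\D=0$, let $\lambda\to0$.) With
$p(y)=\P(y\in E_l\mid\F_t)$ and $\mathcal E=C\ell^{-d-1}\sqrt\D$ we get
\[
  \Bigl|\int_{E_k}\phi_k-\int\phi_l\,p\Bigr|\le\mathcal E,\qquad
  \int\phi_k\,d\mu_k\le\E\Bigl(\int\phi_l\,d\mu_l\Bigm|\F_t\Bigr)+\mathcal E .
\]
By Lemma~\ref{lem:area} and Jensen's inequality, the last expectation is at
most $\sigma^{-1}\I(\int\phi_l\,p)$. Now $\phi_k$ is the Gaussian density of
variance $\bar\sigma^2=\sigma^2+2\ell^2$. For $A=E_k/\bar\sigma$ this means
$\gamma(A)=\int_{E_k}\phi_k$ and $P_\gamma(A)=\bar\sigma\int\phi_k\,d\mu_k$.
Therefore
\[
  P_\gamma(A)-\I(\gamma(A))\le C\bigl(\ell^2+\mathcal E+\sqrt{\mathcal E}\bigr).
\]
Choose $\ell=\D^{1/N_0}$, or let $\ell\to0$ if $\D=0$. The right-hand side is
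then at most $C\D^{2/N_0}$, and \eqref{eq:BBJ} yields
\[
  \inf_\Pi\bigl|(E_k\triangle\Pi)\cap B_1\bigr|^{N_0}\le C\D .
\]
This is trivial if $\D>1$, and it holds for every center $x$.

\emph{Step 3: Passage to the limit.} Integrate in $x$, use \eqref{eq:sumD}, and
undo the scaling. We obtain the asserted inequality with $E_{t/\tau}$ in place
of $K_t$ and with $\E\mu_{t/\tau}(\T^d)$ in place of $f(t)$. The latter is
nonincreasing in $t$, and it is at most $Ct^{-1/2}$ by Lemma~\ref{lem:area}.
Along a subsequence of the schemes of Lemma~\ref{lem:conv} it converges at all
dyadic times. Extend the limit to a nonincreasing function $f$. The left-hand
sides converge by dominated convergence.
\end{proof}

Closeness in $L^1$ does not detect thin parts of the two phases. We remove them
with Lemma~\ref{lem:thick} and absorb the probability of failure in a recursion
in time.

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
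Let $N=N_0d(2d+1)+4$ and $s=t-r^2$. We claim that
\begin{equation}\label{eq:recursion}
  \E\bigl(\eps_r(x,t)^N\mid\F_s\bigr)\le\tfrac12\eps_r(x,s)^N
  +C\sum_{i\ge0}16^{-i}\,\E\bigl(\beta(x,t,2^ir)^{N_0}\mid\F_s\bigr).
\end{equation}
Let $r=1$ and $\eps=\eps_1(x,s)$. By \eqref{eq:persist} we may assume $\eps>0$.
Let $\eta$ be a small constant. Let $\rho$ be the dyadic number in
$(\eta\eps/2,\eta\eps]$, and put $\delta=\eta\rho^{2d}$. Both are
$\F_s$-measurable. Consider the event that $K_t$ is not $(\rho,\delta)$-thick
in $B_{1/\rho}(x)$ or that $\omega>1/\eta$, with $\omega$ as in
Lemma~\ref{lem:persist}. By Lemma~\ref{lem:thick} it has conditional
probability at most $C\eta$. By \eqref{eq:persist} and the Cauchy--Schwarz
inequality, it contributes at most $C\sqrt\eta\,\eps^N$ to the left-hand side
of \eqref{eq:recursion}.

Off this event there are two cases. Suppose first that a half-space $\Pi$
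satisfies $|(K_t\triangle\Pi)\cap B_{2/\rho}(x)|<|B_\delta|$. A point of
$(K_t\triangle\Pi)\cap B_{1/\rho}(x)$ at distance more than $2\rho$ from
$\partial\Pi$ would produce, by thickness, a ball of radius $\delta$ in
$(K_t\triangle\Pi)\cap B_{2/\rho}(x)$. So there is no such point, and
$\eps_1(x,t)\le2\rho\le2\eta\eps$. In the other case
$\beta(x,t,2/\rho)\ge c\eta^d\rho^{d(2d+1)}$, and \eqref{eq:persist} gives
\[
  \eps_1(x,t)^N\le C_\eta\rho^N\le C_\eta\,\rho^4\beta(x,t,2/\rho)^{N_0}.
\]
Fixing $\eta$ small proves \eqref{eq:recursion}.

Write $X(t)=\E\int_{\T^d}\eps_r(x,t)^N\,dx\le1$. By \eqref{eq:recursion} and
Lemma~\ref{lem:L1},
\[
  X(t)\le\tfrac12X(t-r^2)+Cr\sum_{i\ge0}8^{-i}\bigl(f(t)-f(t+4^ir^2)\bigr).
\]
Let $t_0$ be a point of differentiability of $f$. Then
$|f(t')-f(t_0)|\le L|t'-t_0|$ for some $L$ and all $t'\ge t_0/4$. For
$t\in[t_0-2r^2,t_0]$, the last term evaluated at the time $t-jr^2\ge t_0/4$ is
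therefore at most $CL(j+1)r^3$. Iterating $k=\lfloor t_0/(2r^2)\rfloor$ times
gives $X(t)\le2^{-k}+CLr^3$, which proves the proposition.
\end{proof}

\section{Regularity of flat fronts}\label{sec:flat}

\begin{proposition}[Flat fronts become smooth]\label{prop:flat}
For every $N'$ there is $C(N')$ such that, for all $s\ge0$, $r>0$ and
$x\in\R^d$,
\[
  \P\bigl(\Sing\cap\,(B_r(x)\times[s+r^2,s+2r^2])\ne\emptyset\bigm|\F_s\bigr)
  \le C(N')\,\eps_r(x,s)^{N'} .
\]
\end{proposition}

Throughout the section we condition on $\F_s$ and normalize $x=0$, $s=0$, $r=1$
and $\zeta(0)=0$. A \emph{frame} consists of a point $(x_0,t_0)$ with
$|x_0|\le2$ and $t_0\in[\frac12,\frac52]$, and of a unit vector $e$. In a frame
we use the moving coordinates $(y',z,t)$ given by
\[
  y=x_0+y'+\bigl(z+\zeta(t)-\zeta(t_0)\bigr)e,\qquad y'\perp e,
\]
and the cylinders $Q_\rho=\{|y'|<\rho,\ |z|<\rho,\ |t-t_0|<\rho^2\}$. We say
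that \emph{$K$ lies between $g_-$ and $g_+$ in $Q_\rho$} if
$\{z<g_-\}\subset K\subset\{z\le g_+\}$ within $Q_\rho$.

Several parallel sheets in a thin slab would obstruct any improvement of
flatness. The first lemma says that the noise excludes them, in an averaged
sense. Fix a small $\delta_1>0$. A pair of dyadic numbers $(\rho,\delta)$ is
\emph{admissible} if $\rho\le\frac14$ and $\delta\le\delta_1\rho^{1/2}$. For
such a pair and a frame put
\[
  a=\delta^{1/4}\rho,\qquad q=x_0-\zeta(t_0)e,\qquad
  Z=\{y'+ze:|y'|<\rho,\ |z|<\delta\rho\},
\]
and for $b\in\R$
\[
  Z_t(b)=Z\cap\bigl(K_t^b-q-(\zeta(t)+b)e\bigr),\qquad
  Y(t)=\frac{|Z_t(2a)|-|Z_t(-2a)|}{|Z|}.
\]
The sets $Z_t(b)$ increase with $b$, because $K_t^b+b'e\subset K_t^{b+b'}$ for
$b'\ge0$. In particular $0\le Y\le1$.

\begin{lemma}\label{lem:good}
There is an event $\G$ of probability at least $1-C(N')\delta_1^{N'}$, for
every $N'$, on which
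\begin{equation}\label{eq:holder}
  |\zeta(t)-\zeta(t')|\le\delta_1^{-1/8}|t-t'|^{15/32}
  \quad\text{for }t,t'\in[0,3],
\end{equation}
and on which, for all admissible pairs and all frames,
\begin{equation}\label{eq:onesheet}
  \int_{t_0-\rho^2}^{t_0+\rho^2}Y(t)\,dt\le C\delta^{1/8}\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
The H\"older norm has Gaussian tails, which takes care of \eqref{eq:holder}.
Fix an admissible pair, deterministic $q$ and $e$, and
$t_1\in\rho^2\Z\cap[\frac12,\frac52]$. Let $m=4\lceil\delta^{-1/4}\rceil$ and
$\tau=4\rho^2/m$. Let $h$ increase linearly from $0$ to $4a$ on $[t-\tau,t]$.
By Lemma~\ref{lem:dilation}(ii), $K_t[\zeta]^{2a}\subset K_t[\zeta+h]^{-2a}$.
Since $(\zeta+h)(t)-2a=\zeta(t)+2a$, this says that
\[
  Z_t(2a)[\zeta]\subset Z_t(-2a)[\zeta+h].
\]
By \eqref{eq:TV} it follows that
$\E(Y(t)\mid\F_{t-\tau})\le Ca/\sqrt\tau\le C\delta^{1/8}$.

We have $\exp y\le1+2y$ on $[0,1]$. By successive conditioning, the exponential
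of the sum of $Y$ over $m$ times with spacing $\tau$ has mean at most
$\exp(Cm\delta^{1/8})$. Let $\bar Y$ be the average of $Y$ over
$|t-t_1|<2\rho^2$. Jensen's inequality gives the same bound for the mean of
$\exp(m\bar Y)$. So $\bar Y\le(C+1)\delta^{1/8}$ outside an event of
probability at most $\exp(-\delta^{-1/8})$.

Apply this to all $\rho$, all $t_1$, and all $(q,e)$ in a $\delta^5$-net of
$\{|q|\le1/\delta,\ |e|=1\}$. Since $\rho\ge\delta^2$, there are at most
$\delta^{-C}$ choices for each $\delta$. Summing over dyadic
$\delta\le\delta_1$ gives the bound on the probability. Finally, if
\eqref{eq:holder} holds, then every frame has $|q|\le1/\delta$, and moving
$(q,e)$ by $\delta^5$ changes $Y$ by at most $C\delta$. This gives
\eqref{eq:onesheet} for all frames.
\end{proof}

The rest of the argument is pathwise.

\begin{lemma}[Caloric approximation]\label{lem:caloric}
Let $\delta_1$ be small and assume that $\G$ occurs. Let $(\rho,\delta)$ be
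admissible, and suppose that in some frame $K$ lies between $\pm\delta\rho$ in
$Q_\rho$. Then there is a solution $g(y',t)$ of the heat equation with
$|g|\le2\delta\rho$ such that $K$ lies between $g\pm C\delta^{9/8}\rho$ in
$Q_{\rho/2}$.
\end{lemma}

\begin{proof}
Rescale and translate so that $\rho=1$, $x_0=0$, $t_0=0$ and $\zeta(0)=0$. By
\eqref{eq:holder} and admissibility,
\begin{equation}\label{eq:holder2}
  |\zeta(t)-\zeta(t')|\le C\delta^{-1/8}|t-t'|^{1/3}\quad\text{on }[-2,2].
\end{equation}
Mollification gives a smooth path $\xi$ on $[-1,1]$ with $|\xi-\zeta|\le a/2$
and $|\dot\xi|\le C\delta^{-3/8}a^{-2}=C\delta^{-7/8}$. Put
$r_\pm=a\pm(\xi-\zeta)\in[a/2,3a/2]$.

\emph{Step 1: Two graphs.} Let $K^+=K$, let $K^-$ be the space-time closure of
the complement of $K$, and define $A^\pm$ by $A_t^\pm=(K_t^\pm)^{r_\pm(t)}$.
The indicator function of $A^+$ is the upper relaxed limit of
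$\min\{1,(1+ju^{r_+})_+\}$ as $j\to\infty$. That of $A^-$ is the upper relaxed
limit of $\min\{1,(j(-u)^{r_-})_+\}$. By Lemma~\ref{lem:dilation}(i),
$\one_{A^\pm}$ is a subsolution of \eqref{eq:level} with path $\pm\xi$. For
$|y'|<\frac34$ and $|t|<1$ define
\begin{align*}
  v^+(y',t)&=\max\{z\in[-\tfrac12,\tfrac12]:y'+(z+\xi(t)+a)e\in A^+_t\},\\
  v^-(y',t)&=\min\{z\in[-\tfrac12,\tfrac12]:y'+(z+\xi(t)-a)e\in A^-_t\}.
\end{align*}
Note that $\xi\pm a=\zeta\pm r_\pm$. The functions $\pm v^\pm$ are upper
semicontinuous, $-\delta\le v^-\le v^+\le\delta$, and $K$ lies between $v^-$
and $v^+$.

The point of $A_t^+$ that defines $v^+$ lies on a ball of radius $r_+\gg\delta$
contained in $A_t^+$, whose center has height $z\le\delta$. The vertical chord
of this ball reaches down into $\{z<-\delta\}\subset K$. Hence the vertical
section of $Z_t(r_+)$ over $y'$ is the interval from $-\delta$ to $v^+$.

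For all but countably many $t$, the slice $K_t^-$ is the closure of
$\complement K_t$. Indeed, if $\bar B_{2\eta}(y)\subset K_t$, then $K^-$ misses
$B_\eta(y)$ during a short open time interval after $t$, by
Lemma~\ref{lem:balls}. So for each rational ball only countably many times are
exceptional. For the other times, the same chord argument shows that
$Z_t(-r_-)$ agrees with $\{-\delta<z<v^-\}$ over $|y'|<\frac34$, up to a null
set. Thus \eqref{eq:onesheet} yields
\begin{equation}\label{eq:gap}
  \int_{-1}^1\int_{|y'|<3/4}(v^+-v^-)\le C\delta^{9/8}.
\end{equation}

\emph{Step 2: Linearization.} Let a smooth function $\varphi$ touch $v^+$ from
above, and put $Q=(1+|\nabla\varphi|^2)^{1/2}$. Testing $\one_{A^+}$ with
$\varphi+\xi+a-y\cdot e$ gives
\[
  \partial_t\varphi\le\Delta\varphi
  -Q^{-2}\,\nabla\varphi\cdot D^2\varphi\,\nabla\varphi+\dot\xi\,(Q-1).
\]
The ball from Step~1 touches the graph of $\varphi$ from below, and the
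vertical component of its normal there is at least $1-2\delta/r_+$. So $Q\le2$
and $D^2\varphi\ge-Ca^{-1}I$. Consequently
$\partial_t\varphi\le\Delta\varphi+\lambda|\nabla\varphi|^2$ with
$\lambda=C\delta^{-7/8}$. The argument for $v^-$ is symmetric. It follows that
\[
  w^+=\frac{\exp(\lambda v^+)-1}{\lambda},\qquad
  w^-=\frac{1-\exp(-\lambda v^-)}{\lambda}
\]
are a subsolution and a supersolution of the heat equation. They satisfy
$w^-\le v^-\le v^+\le w^+$ and
$|w^\pm-v^\pm|\le\lambda\delta^2\le C\delta^{9/8}$.

By \eqref{eq:gap} and the mean value inequality for the nonnegative subsolution
$w^+-w^-$, we have $w^+-C\delta^{9/8}\le w^-$ on
$\{|y'|\le\frac23,\ |t|\le\frac12\}$. The left-hand side is upper
semicontinuous and the right-hand side is lower semicontinuous, so a continuous
function lies between them. Solve the heat equation with this function as data
on the parabolic boundary. By comparison, the solution $g$ satisfies
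$w^+-C\delta^{9/8}\le g\le w^-$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
We may assume that $K_0$, the set at the normalized time $0$, is $\eps$-flat at
$(0,1)$ with $\eps$ small. Take $\delta_1=C_1\eps$ with a large constant $C_1$.
By Lemma~\ref{lem:good} it suffices to show that on $\G$ every
$(x_0,t_0)\in\Gamma$ with $|x_0|<2$ and $t_0\in(\frac12,\frac52)$ is regular.
Let $\alpha=15/16$. Below we apply Lemma~\ref{lem:caloric} with
$\delta\le C\eps\rho^\alpha$, rounded up to a dyadic number. Such pairs are
admissible if $C_1$ is large.

\emph{Step 1: The tangent plane.} By Lemma~\ref{lem:persist} and
\eqref{eq:holder}, there is a frame at $(x_0,t_0)$ in which $K$ lies between
$\pm C\eps$ in $Q_{1/4}$. Suppose that $K$ lies between $\pm\delta\rho$ in
$Q_\rho$ for a direction $e$, and let $g$ be given by
Lemma~\ref{lem:caloric}. Since $(x_0,t_0)\in\Gamma$, we have
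$|g(0,t_0)|\le C\delta^{9/8}\rho$. Let $p=\nabla g(0,t_0)$. Interior estimates
give $|p|\le C\delta$ and
\[
  |g-p\cdot y'|\le C(\theta^2\delta+\delta^{9/8})\rho
  \quad\text{on }Q_{2\theta\rho},\qquad\theta\le\tfrac18 .
\]
Replace $e$ by $e'=(e-p)/|e-p|$. Apart from a rotation, this shifts the moving
coordinates by the vector $(\zeta(t)-\zeta(t_0))(e-e')$. By \eqref{eq:holder2}
its length is at most $C\delta^{7/8}\rho$, and its component along $e'$ is at
most $C\delta^{15/8}\rho$. Fix a small dyadic $\theta$, and then take $\eps$
small. In the new frame $K$ lies between $\pm\theta^\alpha\delta\cdot\theta\rho$
in $Q_{\theta\rho}$.

We iterate. The directions converge geometrically to a unit vector $\nu$. The
same estimate for the change of frame shows that, in the frame given by $\nu$,
the set $K$ lies between $\pm C\eps\rho^{1+\alpha}$ in $Q_\rho$ for all
$\rho\le\frac18$.

\emph{Step 2: Second order expansion.} Apply Lemma~\ref{lem:caloric} in this
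fixed frame for each dyadic $\rho\le\frac18$. We obtain caloric functions
$g_\rho$ such that $K$ lies between $g_\rho\pm C\rho^{2+\alpha'}$ in
$Q_{\rho/2}$, where $\alpha'=\frac98\alpha-1>0$. In particular
$|g_\rho-g_{\rho/2}|\le C\rho^{2+\alpha'}$ on $Q_{\rho/4}$. Apply interior
estimates to these differences and sum over the scales. The parabolic Taylor
polynomials of degree two of $g_\rho$ at $(0,t_0)$ converge to a caloric
polynomial $\Pi$, and $|g_\rho-\Pi|\le C\rho^{2+\alpha'}$ on $Q_{\rho/8}$. By
Step~1, $\Pi$ has no terms of degree less than two. Thus
\begin{equation}\label{eq:expansion}
  \begin{gathered}
  \Pi=\tfrac12\,y'\cdot By'+(t-t_0)\tr B,\qquad|B|\le C,\\
  K\text{ lies between }\Pi\pm C\rho^{2+\alpha'}\text{ in }Q_\rho
  \text{ for all }\rho\le c .
  \end{gathered}
\end{equation}

\emph{Step 3: Smoothness.} The expansion \eqref{eq:expansion} holds uniformly
at all the points of $\Gamma$ under consideration. Taking $t=t_0$ shows that
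the time slices of $\Gamma$ coincide locally with $\partial K_t$, and that they
are uniformly $C^{2+\alpha'}$ hypersurfaces, with $H=-\tr B$. So $\varrho$ is
uniformly $C^{2+\alpha'}$ in space in a tubular neighborhood of fixed width.
Let $y=x_0+b\nu$ with $|b|$ small. For $t$ close to $t_0$ this point has the
moving coordinates $y'=0$ and $z=b-\zeta(t)+\zeta(t_0)$. Hence
\eqref{eq:expansion} gives
\[
  \varrho(y,t)=\varrho(y,t_0)+(t-t_0)H(x_0,t_0)
  +O\bigl(|t-t_0|^{1+\alpha'/2}\bigr).
\]
Therefore $\varrho$ is also uniformly $C^{1+\alpha'/2}$ in time, and it belongs
locally to the parabolic H\"older class of order $2+\alpha'$. Expressing the
curvature at the foot point through $D^2\varrho$, we find
\[
  \partial_t\varrho=\tr\Bigl[D^2\varrho\,
  \bigl(I-(\varrho-\zeta(t))D^2\varrho\bigr)^{-1}\Bigr].
\]
On $\Gamma$ this is \eqref{eq:classical}. Near $\Gamma$ the equation is
uniformly parabolic, smooth in $(\varrho,D^2\varrho)$, and H\"older continuous
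in $t$. Spatial difference quotients and the interior Schauder estimates
\cite{Krylov} give continuity of $\nabla^k\varrho$ and
$\partial_t\nabla^k\varrho$ for all $k$.
\end{proof}

\section{Removal of the singular points}\label{sec:removal}

We now let $d\le3$. For a closed set $A$, the quantity $m_A(x)$ defined in
Appendix~\ref{sec:dist} measures how far $x$ is from being a critical point of
$\dist(\cdot,A)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The singular times form a relatively closed set, since $\Sing$ is closed and
$\T^d$ is compact. Regularity of all the points of $\Gamma$ in a rational time
interval is a Borel condition on the path, and it involves the path only up to
the end of that interval. So Fubini's theorem applies, and it suffices to show
that a time $t_0$ as in Proposition~\ref{prop:apriori} is almost surely not
singular. The event $\Sigma=\{t_0\text{ is singular}\}$ belongs to
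$\F_{t_0+}$, which equals $\F_{t_0-}$ for the Brownian filtration.

Let $r$ be a small dyadic number and rescale so that $r=1$. Denote the rescaled
torus by $\T$. Since $d\le3$, Proposition~\ref{prop:apriori} becomes
\begin{equation}\label{eq:critical}
  \E\int_\T\eps_1(x,t)^N\,dx\le C_0
  \quad\text{for dyadic times }t\in[t_0-2,t_0],
\end{equation}
with $C_0$ independent of $r$. Fix $q>0$. We choose constants in the following
order, all independently of $r$.
\begin{itemize}
\item Let $M=C_0/q$ and $J=\lceil CM\rceil$, with $C$ as in Step~2.
\item Let $\mu$ be given by Lemma~\ref{lem:sard} for $J$ sets, and put
$a=\mu/2$.
\item Let $\theta$ be small in terms of $M$ and $\mu$, and put
$\eta=\mu\theta^2/8$.
\item Let $\delta\le\eta/4$ be small in terms of $\eta$, $C_0$ and $q$, and put
$\tau=\delta^2/(16n)$.
\end{itemize}
Finally choose a dyadic time $t\in[t_0-1,t_0]$ such that $t'=t+2\tau$ satisfies
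$t_0\in[t'+\theta^2,t'+2\theta^2]$.

\emph{Step 1: The state at time $t$.} We claim that with probability at least
$1-2q$,
\begin{equation}\label{eq:state}
  \int_\T\eps_1(x,t)^N\,dx\le M\quad\text{and}\quad
  K_t\text{ is $(\eta,\delta)$-thick in }\R^d .
\end{equation}
By \eqref{eq:critical}, the first property fails with probability at most $q$.
For the second, note that $K_t$ is $(\eta,\delta)$-thick in $B_1(x)$ whenever
$\eps_1(x,t)<\eta/4$. By Lemma~\ref{lem:thick}, \eqref{eq:persist} and Markov's
inequality, the probability given $\F_{t-1}$ that thickness fails in $B_1(x)$
is at most
\[
  C\min\bigl\{\eta^{-d}\delta,\ \eta^{-2N}\eps_1(x,t-1)^{2N}\bigr\}
  \le C_\eta\sqrt\delta\,\eps_1(x,t-1)^N .
\]
Sum over a cover of $\T$ by unit balls, using \eqref{eq:elementary} and
\eqref{eq:critical}. Thickness fails somewhere with probability at most
$C_\eta C_0\sqrt\delta$, and this is at most $q$ if $\delta$ is small.

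In Steps 2 to 4 we condition on $\F_t$ and assume \eqref{eq:state}. If
$K_t=\emptyset$, then $K$ stays empty by Lemma~\ref{lem:balls} and $t_0$ is not
singular. So let $K_t\ne\emptyset$, and put $\dd=\dist(\cdot,K_t)$.

\emph{Step 2: A noncritical distance.} Let $\eps_1(y,t)<\frac18$ and
$\frac12\le\dd(y)\le3$, and let $e$ be the direction of flatness. Every nearest
point $p\in K_t$ of $y$ satisfies $(y-p)\cdot e\ge\dd(y)-\frac14$. Hence
$m_{K_t}(y)\ge\frac12$. On the other hand, by \eqref{eq:elementary} and
\eqref{eq:state}, the set $\{y\in\T:\eps_1(y,t)\ge\frac18\}$ is covered by at
most $CM\le J$ unit balls. Apply Lemma~\ref{lem:sard} to the corresponding
translates of $K_t$. We find $\ell\in[1,2]$ such that
\[
  m_{K_t}\ge\mu\quad\text{on all of }\{|\dd-\ell|\le\mu\}.
\]
Put $D=\{\dd\ge\ell\}$.

\emph{Step 3: An excursion of the noise.} Let $\Lambda$ be the event that on
$[t,t']$ the increment $\zeta-\zeta(t)$ stays within $\delta/4$ of the
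piecewise linear function with the values $0$, $\ell$ and $\ell-a$ at the times
$t$, $t+\tau$ and $t'$. By the Cameron--Martin theorem,
$\P(\Lambda\mid\F_t)\ge p_0$ for a constant $p_0>0$ that does not depend on
$\ell$ or $r$.

Assume that $\Lambda$ occurs. We apply Lemma~\ref{lem:balls} four times. Each
time the relevant radius $\rho_\pm$ is at least $\delta/2$, so the curvature
term costs at most $\delta/4$.

Consider first $[t,t+\tau]$. If $\dd(y)\ge\ell+2\eta$, then
$B_\eta(y)\subset\complement K_{t+\tau}$. If $\dd(y)\le\ell-\eta$, then by
thickness $y$ is within distance $\ell$ of the center of a ball of radius
$\delta$ in $K_t$. This ball grows to a radius larger than $\ell$, so
$y\in K_{t+\tau}$.

Now consider $[t+\tau,t']$. The balls $B_\eta(y)$ just found grow to a radius
larger than $a$. A point at distance at least $a+\eta$ from
$\{\dd\ge\ell-\eta\}$ is the center of an open ball of radius $a+\eta$ in
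$K_{t+\tau}$, so it belongs to $K_{t'}$. Altogether
\[
  \{\dd\ge\ell+2\eta\}^a\subset\complement K_{t'}
  \subset\{\dd\ge\ell-\eta\}^{a+\eta}.
\]
Since $8\eta/\mu=\theta^2$, Lemma~\ref{lem:reach}(i) turns this into
\begin{equation}\label{eq:offset}
  D^{a-\theta^2}\subset\complement K_{t'}\subset D^{a+\theta^2}.
\end{equation}

Let $R=\theta^{3/4}\ll a$ and $y\in\R^d$. If $|\dist(y,D)-a|>2R$, then $B_R(y)$
lies in one phase at time $t'$. Otherwise let $x\in D$ be nearest to $y$, and
put $\nu=(x-y)/|x-y|$ and $z=x-a\nu$, so that $|y-z|\le2R$. By
\eqref{eq:offset} and Lemma~\ref{lem:reach}(ii),
\[
  B_{a-\theta^2}(z+a\nu)\subset\complement K_{t'},\qquad
  B_{a-\theta^2}(z-a\nu)\subset K_{t'} .
\]
Within $B_R(y)$, the set $K_{t'}$ therefore differs from a half-space only in a
slab of half-width $\theta^2+CR^2/a$. This is at most $\theta^{5/4}$ if
$\theta$ is small. In both cases $\eps_\theta(y,t')\le\theta^{1/4}$. On
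$\Lambda$ the path oscillates by at most $3$, so \eqref{eq:persist} and
\eqref{eq:elementary} also apply. We conclude that
\begin{equation}\label{eq:after}
  \eps_\theta(y,t')\le\min\bigl\{\theta^{1/4},\ C\eps_1(y,t)/\theta\bigr\}
  \quad\text{for all }y .
\end{equation}

\emph{Step 4: The remaining time.} Cover $\T$ by balls of radius $\theta$, and
apply Proposition~\ref{prop:flat} at time $t'$ with $N'=N+4(N+d+1)$. By
\eqref{eq:elementary}, \eqref{eq:after} and \eqref{eq:state}, on $\Lambda$ we
have
\[
  \P(\Sigma\mid\F_{t'})\le C\theta^{-d}\int_\T\eps_\theta(y,t')^{N'}dy
  \le C\theta^{-d}\,\theta^{N+d+1}\,\theta^{-N}M\le\tfrac12,
\]
provided that $\theta$ is small. Hence $\P(\Sigma\mid\F_t)\le1-p_0/2$ whenever
\eqref{eq:state} holds.

\emph{Step 5: Conclusion.} Return to the original scale. For each small dyadic
$r$ we have found a time $t(r)\in[t_0-r^2,t_0)$ such that
\[
  \P\bigl(\P(\Sigma\mid\F_{t(r)})\le1-p_0/2\bigr)\ge1-2q,
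\]
with $p_0>0$ independent of $r$. By L\'evy's zero--one law,
$\P(\Sigma\mid\F_{t(r)})\to\one_\Sigma$ almost surely as $r\to0$. It follows
that $\P(\Sigma)\le2q$. Since $q$ was arbitrary, $\P(\Sigma)=0$.
\end{proof}

\appendix
\section{Distance functions}\label{sec:dist}

Let $A\subset\R^d$ be closed and nonempty, and let $\dd=\dist(\cdot,A)$. For
$x\notin A$, let $\partial\dd(x)$ be the convex hull of the vectors
$(x-p)/|x-p|$, where $p$ ranges over the nearest points of $x$ in $A$. Put
$m_A(x)=\min\{|g|:g\in\partial\dd(x)\}$. The one-sided derivative of $\dd$ at
$x$ in a direction $w$ is $\min_{g\in\partial\dd(x)}g\cdot w$. Moreover,
\begin{equation}\label{eq:semiconcave}
  \dd(y)\le\dd(x)+g\cdot(y-x)+\frac{|y-x|^2}{2\dd(x)}
  \quad\text{for all }g\in\partial\dd(x)\text{ and }y\in\R^d .
\end{equation}
The theorem of Ferry and Fu \cite{Ferry,Fu} (see also \cite{RZ}) states that
for $d\le3$ the set of critical values $\{\dd(x):x\notin A,\ m_A(x)=0\}$ has
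Lebesgue measure zero. We need a uniform version.

\begin{lemma}\label{lem:sard}
Let $d\le3$ and $J\in\N$. There is $\mu\in(0,\frac14)$ with the following
property. For any nonempty closed sets $A_1,\dots,A_J$ there is $\ell\in[1,2]$
such that $m_{A_i}(x)\ge\mu$ whenever $|x|\le1$ and
$|\dist(x,A_i)-\ell|\le\mu$.
\end{lemma}

\begin{proof}
Suppose that the claim fails for $\mu=1/j$ and sets $A_i^j$. Along a
subsequence, each $\dist(\cdot,A_i^j)$ converges locally uniformly, either to
$\infty$ or to the distance function of a closed set $A_i$. Choose
$\ell\in[1,2]$ that is not a critical value for any $A_i$. Along a further
subsequence there are an index $i$ and points $x_j\to x$ with
$\dist(x_j,A_i^j)\to\ell$ and $m_{A_i^j}(x_j)\to0$. Nearest points of $x_j$ in
$A_i^j$ accumulate at nearest points of $x$ in $A_i$. Hence $m_{A_i}(x)=0$ and
$\dist(x,A_i)=\ell$, a contradiction.
\end{proof}

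The last lemma is a quantitative form of the positive reach property in
\cite{Fu,CCLT}.

\begin{lemma}\label{lem:reach}
Let $\ell\ge1$ and $0<\mu<\frac14$, and suppose that $m_A\ge\mu$ on
$\{|\dd-\ell|\le\mu\}$. Put $D=\{\dd\ge\ell\}$.
\begin{enumerate}[(i)]
\item For $0<\eta\le\mu$ we have
$\{\dd\ge\ell-\eta\}\subset\{\dd\ge\ell+\eta\}^{4\eta/\mu}$.
\item Let $y\notin D$, let $x\in D$ be a nearest point of $y$, and put
$\nu=(x-y)/|x-y|$. Then $D\cap B_\mu(x-\mu\nu)=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_0$ be the element of least norm of $\partial\dd$ at a point of
$\{|\dd-\ell|\le\mu\}$. Then $g\cdot g_0\ge|g_0|^2$ for all $g\in\partial\dd$,
so $\dd$ increases at rate at least $\mu$ in the direction of $g_0$.

(i) Let $|\dd(x)-\ell|\le\eta$, and let $y$ maximize $\dd(y)-\frac\mu2|y-x|$
over $\{\dd\le\ell+\eta\}$. Then $\dd(y)\ge\ell-\eta$ and
$|y-x|\le4\eta/\mu$. If $\dd(y)<\ell+\eta$, moving in the direction of $g_0$
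would increase the objective. So $\dd(y)=\ell+\eta$.

(ii) We have $\dd(x)=\ell$. The cone generated by $\partial\dd(x)$ is closed
and convex. If it did not contain $\nu$, there would be a vector $w$ with
$w\cdot\nu<0\le w\cdot g$ for all $g\in\partial\dd(x)$. After adding a small
multiple of $g_0$, both inequalities are strict. For small $t>0$ the point
$x+tw$ would then lie in $D$ and be closer to $y$, which is impossible. So
$g=|g|\nu$ for some $g\in\partial\dd(x)$, and $|g|\ge\mu$. By
\eqref{eq:semiconcave}, every $x'\in D$ satisfies
$\nu\cdot(x'-x)\ge-|x'-x|^2/(2\mu)$. This is the same as
$|x'-(x-\mu\nu)|\ge\mu$.
\end{proof}

\end{document}
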